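\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assnot}[equation]{Assumption-Notation}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\mf}{\mathfrak}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
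\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}
\newcommand{\ver}[1]{^{(#1)}}

\title{The classification of birationally PI projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A noetherian connected graded domain of Gelfand-Kirillov dimension 3 is a {\em birationally PI projective surface} if its function division ring is finite over a central function field in two variables. This is the second of the four cases in Artin's conjectural list of noncommutative surfaces. We classify these rings over an uncountable algebraically closed field of any characteristic, with no hypotheses on homological properties or on degrees of generators. Up to Veronese subrings, they are exactly the rings obtained from a maximal order on a normal projective surface by twisting, na\"ive blowing up, imposing idealizer conditions, and gluing along an invariant curve. The birationally commutative case is due to Sierra and to Rogalski and Stafford; our methods are different.
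\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{INTRO}

A {\em noncommutative projective surface} is a noetherian connected graded domain of Gelfand-Kirillov dimension 3. The program to classify these rings has two parts: to list their function division rings, and to find all the surfaces with a given one. In this paper we carry out the second part for the division rings that satisfy a polynomial identity.

Throughout, $\kk$ is an uncountable algebraically closed field. A noncommutative projective surface $R$ has a graded quotient ring
\[ Q = Q_{\gr}(R) = D[z, z^{-1}; \sigma], \]
where $D$ is a division ring, the {\em function field} of $R$. Artin \cite[Conjecture~4.1]{Ar} predicts that $D$ is of one of four types:
\begin{enumerate}
\item a function field in two variables;
\item a finite-dimensional division algebra over such a field;
\item the quotient ring of an Ore extension of the function field of a curve;
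\item the function field of a Sklyanin algebra.
\end{enumerate}
We call $R$ a {\em birationally PI projective surface} if $D$ has finite dimension $d^2$ over its center $K$, and $K$ is a finitely generated field of transcendence degree 2. This covers types (1) and (2). The ring $R$ itself is not PI unless $\sigma$ has finite order on $K$.

Type (1), where $d=1$, is understood. Rogalski and Stafford \cite{RS} showed that the algebras generated in degree 1 are, in large degree, the twisted homogeneous coordinate rings of \cite{AV} and the na\"ive blowups of \cite{KRS, RS-0}. Sierra removed the hypothesis on generators.

\begin{theorem}\label{ithm-Sierra}
{\em (\cite{Si})}
If $d=1$, then some Veronese subring of $R$ is a twisted homogeneous coordinate ring, a na\"ive blowup or an ADC ring on a projective surface, or is obtained from one of these by taking idealizers. \qed
\end{theorem}

Less is known about type (2). When $R$ is itself PI, one has the theory of the trace ring \cite[\S13.9]{MR}. One dimension lower, Artin and Stafford \cite{AS2} describe semiprime graded algebras by means of orders on curves. For strongly noetherian algebras, Chan \cite{Ch} uses moduli stacks of fat point modules to construct maps to twisted rings and to give a criterion for being birationally PI. These results do not cover na\"ive blowups, which are never strongly noetherian. We prove:

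\begin{theorem}\label{ithm-rough}
Let $R$ be a birationally PI projective surface. Then some Veronese subring of $R$ is obtained from the twisted homogeneous coordinate ring of a maximal order on a normal projective surface by na\"ively blowing up finitely many points, imposing left and right idealizer conditions, and gluing along an invariant curve. Conversely, under explicit transversality conditions, every ring built in this way is a birationally PI projective surface.
\end{theorem}

To make this precise, let $Q = D[z,z^{-1};\sigma]$ with $D$ and $K$ as above. Let $X$ be a normal projective model of $K$ on which $\sigma$ acts as an automorphism. A {\em lattice of degree $n$} is a coherent $\sO_X$-subsheaf of the constant sheaf $Q_n$ that spans $Q_n$ over $K$. Lattices are multiplied inside $Q$. If $\Lambda$ is an order on $X$ in $D$, a lattice $\sB$ of degree 1 is a {\em locally principal $\Lambda$-bimodule} if for each $x\in X$ there is $b \in Q_1$ with $\sB_x = \Lambda_x b = b \Lambda_{\sigma x}$. The reduced norms of the local generators $b$ define an invertible sheaf $\Nrd \sB$. The ring
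\[ B(\Lambda, \sB) := \bigoplus_{n \geq 0} H^0(X, \sB^n) \]
is the {\em twisted homogeneous coordinate ring} of $\Lambda$ and $\sB$.

\begin{defn}\label{idef-data}
The tuple $\DD = (X, \sigma, \Lambda, \sB, \sA, \sD, \sC)$ is {\em order data} if:
\begin{itemize}
\item $X$ is a normal projective surface, and $\sigma$ is an automorphism that acts trivially on divisors modulo numerical equivalence;
\item $\Lambda$ is a maximal order on $X$ in $D$, and $\sB$ is a locally principal $\Lambda$-bimodule of degree 1;
\item $\sA$, $\sD$ and $\sC$ are nonzero right, two-sided and left ideal sheaves of $\Lambda$, respectively, with $\sC \sA \subseteq \sD$;
\item the reflexive hull $\sC_0$ of $\sC$ is a locally principal left ideal; we put $\Omega := \Supp \Lambda/\sC_0$;
\item the set $\Sigma$ of points where $\sA \neq \Lambda$, $\sD \neq \Lambda$ or $\sC \neq \sC_0$ is finite, and the orbit of any $p \in \Sigma$ meets $\Sigma \cup \Omega$ only in $p$.
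\end{itemize}
The data is {\em transverse} if in addition:
\begin{itemize}
\item $\Nrd \sB$ is numerically equivalent to $\sL^{\otimes d}$ for an ample invertible sheaf $\sL$;
\item for every point $x$, there are only finitely many $n\in \ZZ$ with $\sigma^n x \in \Omega$;
\item each $p \in \Sigma$ has a {\em critically dense} orbit: the orbit is infinite, and its infinite subsets are dense in $X$.
\end{itemize}
\end{defn}

Given order data, put $\sT_0 := \sO_X$ and
\[ \sT_n := \sA \sB (\sD \sB)^{n-1} \sC \quad (n \geq 1), \qquad T(\DD) := \bigoplus_{n \geq 0} H^0(X, \sT_n). \]
Since $\sC\sA \subseteq \sD$, this is a subring of $B(\Lambda, \sB)$. Our main result is:

\begin{theorem}\label{ithm-main}
$(1)$ If $\DD$ is transverse order data, then $T(\DD)$ is a birationally PI projective surface with graded quotient ring $Q$.

$(2)$ Let $R$ be a birationally PI projective surface. Then there are $m \geq 1$ and transverse order data $\DD$ for $Q_{\gr}(R\ver{m})$ such that $R\ver{m} \subseteq T(\DD)$, and $T(\DD)$ is a finitely generated left and right $R\ver{m}$-module. Moreover, $R_{mn}$ generates $\sT_n$ on a nonempty $\sigma$-stable open set independent of $n$.
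\end{theorem}

Thus $T(\DD)$ plays the role of a normalization of $R\ver{m}$. The passage back to $R\ver{m}$ takes place on a curve. For a proper $\sigma$-stable closed subscheme $Y \subset X$ and $n_0 \geq 1$, consider the ideal
\[ \mf{c}(Y, n_0) := \bigoplus_{n \geq n_0} H^0(X, \sI_Y \sT_n) \]
of $T(\DD)$. In large degree the quotient by this ideal is $\bigoplus_n H^0(Y, \sT_n|_Y)$, a ring of GK-dimension at most 2. We say that a ring is {\em obtained from $T(\DD)$ by gluing} if it is the preimage in $T(\DD)$ of a noetherian graded subalgebra $S \subseteq T(\DD)/\mf{c}(Y,n_0)$, where $T(\DD)/\mf{c}(Y,n_0)$ is a finite left and right $S$-module.

\begin{theorem}\label{ithm-class}
Every ring obtained by gluing from $T(\DD)$, with $\DD$ transverse, is a birationally PI projective surface. Every birationally PI projective surface has a Veronese subring of this form.
\end{theorem}

Theorems~\ref{ithm-main} and \ref{ithm-class} are the precise form of Theorem~\ref{ithm-rough}. In Section~\ref{FINAL} we deduce that, up to Veronese subrings and equivalence of orders, every birationally PI surface is a na\"ive blowup $\bigoplus_n H^0(X, (\sD\sB)^n)$. We also show that $\Sigma = \emptyset$ whenever $R$ is strongly noetherian.

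\begin{example}\label{eg-intro}
Let $\zeta\in\kk$ be a primitive $d$'th root of unity, and let $D$ be the quotient ring of $\kk\langle u,v\rangle/(vu - \zeta uv)$, so $K = \kk(u^d, v^d)$. Let $\sigma(u) = \alpha u$ and $\sigma(v) = \beta v$, with $\alpha, \beta$ algebraically independent over the prime field. The quantum planes generated by $u,v$, by $u^{-1}, u^{-1}v$, and by $v^{-1}, v^{-1}u$ glue to a $\sigma$-stable maximal order $\Lambda$ on $\PP^2$. Take $\sB = \Lambda(1) z$. The point $p$ given by $u^d = v^d = 1$ has a critically dense orbit \cite{R-generic}, and $\Lambda/\sI_p\Lambda \cong \End(\kk^d)$. Choose a subspace $E \subseteq \kk^d$. Let $\sD = \sI_p \Lambda$, let $\sA$ consist of the sections whose value at $p$ has image in $E$, and let $\sC$ consist of those whose value at $p$ kills $E$. This is transverse order data. The cases $0 \neq E \neq \kk^d$ have no counterpart when $d=1$.
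\end{example}

We do not address Artin's conjecture itself. Nor do we describe the subalgebras $S$ in Theorem~\ref{ithm-class} any further. For $d=1$, Theorem~\ref{ithm-Sierra} is sharper on this last point, since it realizes the gluing by a non-normal surface.

The proofs in \cite{RS} and \cite{Si} build $X$ from point modules, or from the rational maps defined by the spaces $R_n$. Neither tool is directly available when $d>1$. We start instead from the Hilbert basis theorem: $R$ stays noetherian after tensoring with the coordinate ring of an affine open subset of $X$. Such base changes are familiar from the study of families of modules \cite{AZ}. Here they show that the sheaves generated by $R$ are noetherian on {\em every} model, and that their sections are finite over $R$, with no ampleness hypothesis. The transversality conditions follow quickly. The remaining difficulty is to choose $X$ so that $R$ is locally principal at the fixed points of $\sigma$. We first show this at every invariant valuation, where the fiber of $R$ is a noetherian ring with bounded Hilbert function, and then descend to a model by compactness. The shape of the data $(\sA, \sD, \sC, \Omega)$ and the orbit-by-orbit analysis in Section~\ref{DIM0} follow \cite{Si}, which in turn builds on \cite{AS}.

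Section~\ref{BACKGROUND} contains background, and Section~\ref{FINITE} the basic finiteness results. In Section~\ref{FIXED} we treat the fixed points. In Section~\ref{AMPLE} we construct $X$, $\Lambda$, $\sB$ and $\sC_0$, and in Section~\ref{DIM0} we construct $\sA$, $\sD$ and $\sC$ and prove Theorem~\ref{ithm-main}(2). Section~\ref{NOETH} proves Theorem~\ref{ithm-main}(1). Gluing and the corollaries are in Section~\ref{FINAL}.

\section{Notation and background}\label{BACKGROUND}

Points are closed unless we say otherwise. A {\em curve} is reduced and irreducible, and we identify it with its generic point. The local ring at a point or curve $x$ is $\sO_x$. Numerical equivalence is written $\equiv$.

For $q \in Q_1$ and $f \in K$ we have $qf = f^\sigma q$, where $f^\sigma = f \circ \sigma$. So if $\sM$ is a coherent subsheaf of $Q_n$, then $\sM_x$ is a left $\sO_x$-module and a right $\sO_{\sigma^n x}$-module, and products are given by
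\[ (\sM \sN)_x = \sM_x \sN_{\sigma^n x}. \]
We regard $\sM$ as a sheaf through its left structure unless we say otherwise. For an invertible sheaf $\sL \subset K$ we write $\sL_n := \sL \sL^\sigma \cdots \sL^{\sigma^{n-1}}$.

Fix $0 \neq z \in Q_1$ and put $\Nrd(a z^n) := \Nrd(a)$ for $a \in D$. Then $\Nrd(qq') = \Nrd(q) \Nrd(q')^{\sigma^n}$ for $q \in Q_n$. Let $O$ be a normal local $\kk$-algebra with fraction field $K$. An {\em $O$-order} is a subring $\Gamma \supseteq O$ of $D$ that is a finite $O$-module and spans $D$. For $\gamma \in \Gamma$ we have $\Nrd \gamma = \gamma \gamma^\sharp=\gamma^\sharp\gamma$ with $\gamma^\sharp \in \Gamma$. In particular $\gamma$ is a unit if and only if $\Nrd \gamma$ is a unit of $O$.

\begin{lemma}\label{lem-general}
Let $V \subset Q_n$ be a finite-dimensional $\kk$-subspace. If $0 \neq q \in OV$ and $V \subseteq \Gamma q$, then $\Gamma v = \Gamma q$ for general $v \in V$.
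\end{lemma}
\begin{proof}
For a basis $(v_i)$ of $V$, the polynomial $\Nrd(\sum t_i v_i q^{-1}) \in O[t_1, t_2,\ldots]$ takes the value 1 at some $O$-point. So it is nonzero modulo the maximal ideal, and its value at a general $\kk$-point is a unit.
\end{proof}

We use these facts about orders over a discrete valuation ring \cite[\S\S18, 39]{Re}. Every one-sided lattice over a maximal order is principal. Repeatedly replacing an order by the left order of its radical leads to a hereditary order. A hereditary order lies in only finitely many maximal orders. On a normal surface, an order is maximal if and only if it is reflexive and is maximal at every curve.

\begin{lemma}\label{lem-principal}
Suppose that $X$ is smooth and that $x \in X$ has infinite orbit. If $\Gamma$ is a maximal $\sO_x$-order, then every reflexive right or left $\Gamma$-lattice is principal.
\end{lemma}
\begin{proof}
We treat right lattices. If the conclusion holds for $\Gamma$ and $\Gamma'$ is another maximal $\sO_x$-order, then $(\Gamma'\Gamma)^{**} = c\Gamma$ for some $c$, so $\Gamma' = c \Gamma c^{-1}$. Hence the conclusion depends only on $x$. Conjugating by $z$, we see that it depends only on the orbit of $x$. So it is enough to fix a maximal order $\Lambda$ on $X$ and to prove it for $\Lambda_x$ outside a finite set of points.

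Let $M$ be a reflexive right $\Lambda_x$-lattice. If $\Lambda_x$ is Azumaya, then $M$ is $\sO_x$-free of rank $d^2$. Its fiber is a $d^2$-dimensional $M_d(\kk)$-module, so is cyclic, and $M$ is cyclic. Otherwise, apart from finitely many points, $x$ lies on exactly one curve $C$ along which $\Lambda$ is not Azumaya. Spread out the radical of $\Lambda_C$. Discarding finitely many more points, we find a normal element $\pi$ in the radical of $\Lambda_x$ such that $\Lambda_x/\pi\Lambda_x$ is Azumaya over a semilocal Dedekind domain $E$ finite over $\sO_{C,x}$. As $M$ has depth 2, the $E$-module $M/M\pi$ is torsion-free. It has the same rank as $\Lambda_x/\pi\Lambda_x$, because $M_C$ is principal. Its fibers over $E$ are therefore cyclic, and $M$ is cyclic by Nakayama's lemma.
\end{proof}

Let $\sT = \bigoplus_{n \geq 0} \sT_n$, where $\sT_0 = \sO_X$ and the $\sT_n$ for $n\geq 1$ are lattices of degree $n$ with $\sT_n \sT_m \subseteq \sT_{n+m}$. This is a graded bimodule algebra in the sense of \cite{KRS}. It is {\em right noetherian} if every graded right ideal is generated by finitely many of its homogeneous components. A sequence $\{\sT_n\}$ of coherent sheaves is {\em right ample} if, for each coherent $\sF$ and all $n \gg 0$, the sheaf $\sF \otimes \sT_n$ is globally generated and has no higher cohomology. We will use the following three theorems.

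\begin{theorem}\label{thm-VdB}
{\em (\cite[Theorem~5.2]{VdB}; see also \cite[\S2]{KRS})}
If $\sT$ is right noetherian and $\{\sT_n\}$ is right ample, then $T = \bigoplus H^0(X, \sT_n)$ is right noetherian. The functors $- \otimes_T \sT$ and $H^0(X,-)$ are inverse equivalences between the categories of noetherian graded right modules modulo bounded modules. In particular, a graded right ideal $J$ of $T$ agrees with $H^0(X, J\sT)$ in large degree. \qed
\end{theorem}

\begin{theorem}\label{thm-commample}
{\em (\cite[Theorem~1.7]{AV}, \cite[Lemma~3.8(2)]{Si-prop})}
Let $\sigma$ be a numerically trivial automorphism of a projective surface $X$, and let $\sL$ be ample. Let $\sI$ be the ideal sheaf of a finite subscheme, possibly empty, whose points have distinct dense orbits. Then the sequence $\{ \sI \sI^\sigma \cdots \sI^{\sigma^{n-1}} \sL_n \}$ is right ample. \qed
\end{theorem}

\begin{theorem}\label{thm-Langer}
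{\em (Maruyama, Langer \cite[Theorem~4.4]{La})}
Let $X$ be a polarized projective surface. Consider the torsion-free sheaves on $X$ for which the first two coefficients of the Hilbert polynomial are fixed, the Euler characteristic is bounded below, and the slopes of subsheaves are bounded above. They form a bounded family. \qed
\end{theorem}

\section{Finiteness and stabilization}\label{FINITE}

In Sections~\ref{FINITE}--\ref{DIM0}, $R$ is a birationally PI projective surface. We repeatedly replace $R$ by a Veronese subring, which is again noetherian \cite[Lemma~4.10]{AS}. This replaces $\sigma$ by a power and does not change $D$. Putting fractions over a common denominator, we see that for any finite-dimensional $V \subset D$ there is a nonzero homogeneous $b\in R$ of positive degree with $Vb \subset R$. So we may make the following assumptions, which pass to Veronese subrings.

\begin{assnot}\label{assnot1}
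The space $R_1$ spans $Q_1$ over $K$. It contains $V_0b_0$ for some $b_0 \neq 0$ and some subspace $1 \in V_0 \subset K$ that generates $K$ as a field. We fix $0 \neq z \in R_1$, and we let $r$ bound the degrees of a set of generators of $R$. If $X$ is a projective model of $K$, we put $\sR_n := \sO_X R_n$.
\end{assnot}

\begin{lemma}\label{lem-Hilbert}
Let $O$ be a localization of a finitely generated commutative $\kk$-algebra. Then $O \otimes_\kk R$ is noetherian. If $O \subseteq K$, then $OR \subseteq Q$ is a noetherian $(O,R)$-bimodule and $RO$ is a noetherian $(R,O)$-bimodule.
\end{lemma}
\begin{proof}
The first claim is the Hilbert basis theorem. The two bimodules are cyclic modules over $O \otimes R$.
\end{proof}

\begin{proposition}\label{prop-finite}
Let $X$ be a projective model of $K$. For $n\geq 0$ let $\sM_n \subseteq Q_n$ be coherent sheaves with $\sM_n R_m \subseteq \sM_{n+m}$. Suppose that there is a nonzero ideal sheaf $\sI$ with $\sI \sM_n \subseteq \sR_n$ for all $n$. Then $\bigoplus_n H^0(X, \sM_n)$ is a finitely generated right $R$-module. The same holds with the two sides exchanged.
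\end{proposition}
\begin{proof}
On an affine open set $U$, a nonzero section of $\sI$ embeds $\bigoplus \sM_n(U)$ in $\sO(U)R$. So $\bigoplus \sM_n$ is a locally finitely generated graded $\sO_X \otimes R$-module, by Lemma~\ref{lem-Hilbert}. Any such module is a quotient of a finite sum of modules $\sO_X(-a) \otimes R(-a')$, and the kernel is again locally finitely generated. The cohomology of $\sO_X(-a) \otimes R$ is $H^i(X, \sO_X(-a)) \otimes R$. By descending induction on $i$, all cohomology groups of all such modules are finitely generated over $R$.
\end{proof}

Now suppose that $\sigma$ is an automorphism of $X$. Given a point or curve $x$, we write
\[ x_i := \sigma^i x, \qquad R(i,j) := \sO_{x_i} R_{j-i} \quad (i \leq j). \]
Then $R(i,j) R(j,l) \subseteq R(i,l)$. For $i<j$ we have
\beq\label{eq-gen}
R(i,j) = \sum_s R(i,j-s) R(j-s,j) = \sum_s R(i,i+s) R(i+s,j),
\eeq
where $1 \leq s \leq \min(r, j-i)$.

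Let $\Gamma$ be an order on $X$ and let $0 \neq b \in R_1$. We say that $x$ is {\em standard} for $(\Gamma, b)$ if
\[ \sO_x R_1 = \Gamma_x b = b \Gamma_{\sigma x} \quad \text{and} \quad R_n \subseteq \Gamma_x b^n \ \text{ for } n \leq r. \]
This holds on a dense open subset of $X$. By \eqref{eq-gen}, if $x_i, \ldots, x_{j-1}$ are standard then
\beq\label{eq-standard}
R(i,j) = \Gamma_{x_i} b^{j-i} = b^{j-i} \Gamma_{x_j}.
\eeq

\begin{lemma}\label{lem-stable}
Let $x$ be a point or curve. Suppose that there are $N\geq 1$, $\sO_{x_i}$-orders $\Gamma_i$, and elements $b_i \in R(i,i+1)$ such that
\[ R(i,j) = \Gamma_i b_i \cdots b_{j-1} = b_i \cdots b_{j-1} \Gamma_j \]
whenever $N \leq i<j$ or $i<j \leq -N$. Put $N' := N+r+1$, and let $i<j$.

$(1)$ If $j \geq N'$, then $R(i,j) \Gamma_j = R(i,j)$ and $R(i,j+1) = R(i,j) b_j$.

$(2)$ If $i \leq -N'$, then $\Gamma_i R(i,j) = R(i,j)$ and $R(i-1,j) = b_{i-1} R(i,j)$.
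\end{lemma}
\begin{proof}
In the first sum in \eqref{eq-gen}, each factor $R(j-s,j)$ is a right $\Gamma_j$-module. Hence so is $R(i,j)$. In the corresponding sum for $R(i,j+1)$, the last factor is $\Gamma_j b_j$ if $s=1$, and is $R(j+1-s,j)b_j$ if $s>1$. So $R(i,j+1) \subseteq R(i,j) \Gamma_j b_j = R(i,j) b_j$, and the other inclusion is clear. Part (2) is symmetric.
\end{proof}

\section{Fixed points and invariant curves}\label{FIXED}

We first find a model on which $\sigma$ lies in a connected algebraic group.

\begin{lemma}\label{lem-model}
After passing to a Veronese subring, there is a smooth projective model $X$ of $K$ on which $\sigma$ is an automorphism, and on which $\sigma$ generates a dense subgroup of a connected algebraic group $G \subseteq \Aut(X)$. For any such model:

$(1)$ $\sigma$ is numerically trivial, periodic points are fixed, and periodic curves are invariant;

$(2)$ if $x$ has a dense orbit and $I\subseteq \ZZ$ is such that $\{\sigma^n x\}_{n \in I}$ is not dense, then $\{\sigma^{-n} x\}_{n \in I}$ is not dense.
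\end{lemma}
\begin{proof}
The subalgebra of $R$ generated by $V_0b_0$ has GK-dimension at most 3, and its graded quotient ring is $K[b_0, b_0^{-1}; \sigma]$. By \cite[Theorem~1.1]{R-GK}, in the form given in \cite[Theorem~3.1 and Lemma~3.2]{Si}, $\sigma$ is an automorphism of a smooth projective model $X$, and a power of $\sigma$ is numerically trivial. The graphs of numerically trivial automorphisms all have the same Hilbert polynomial, so they lie in finitely many components of $\Aut(X)$. Hence the closure of $\langle \sigma \rangle$ is an algebraic group. After replacing $\sigma$ by a power, this group $G$ is connected.

Every positive power of $\sigma$ generates a dense subgroup of $G$, and (1) follows. In (2), the orbit map $G \to X$ of $x$ is dominant. It is injective, since $G$ is commutative and acts faithfully. So $\dim G = 2$. Thus $\{\sigma^n\}_{n \in I}$ lies in a closed subset of $G$ of dimension at most 1, and so does its image under inversion.
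\end{proof}

The group $G$ also acts on the blowup of $X$ at a fixed point. We will use such blowups to make $R$ locally principal at all fixed points, in the following sense.

\begin{defn}\label{def-good}
Let $O$ be a $\sigma$-stable normal local $\kk$-algebra with fraction field $K$. We say that $O$ is {\em good in degree $m$}, where $m\geq 1$, if there are $0 \neq b \in O R_m$ and an $O$-order $\Gamma$ such that
\[ b \Gamma = \Gamma b \quad \text{and} \quad R_{nm} \subseteq \Gamma b^n \ \text{ for all } n \geq 0. \]
A fixed point or invariant curve is {\em good} if its local ring is good in some degree.
\end{defn}

If $O$ is good in degree $m$, it is good in all degrees divisible by $m$. The last condition in the definition need only be checked on generators of $R\ver{m}$. So goodness is expressed by finitely many elements of $K$ lying in $O$, once we fix a basis of $D$.

\begin{lemma}\label{lem-exact}
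If $O$ is noetherian and good, then $\Gamma$ may be chosen so that $O R_{nm} = \Gamma b^n = b^n \Gamma$ for $n \gg 0$.
\end{lemma}
\begin{proof}
The modules $O R_{nm} b^{-n}$ and $b^{-n} O R_{nm}$ form ascending chains in $\Gamma$. Their limits $\Gamma_1$ and $\Gamma_2$ satisfy $\Gamma_1 = b^n \Gamma_2 b^{-n}$ for all $n \gg 0$. So they are equal and are normalized by $b$. It follows that $\Gamma_1$ is an order with the required properties.
\end{proof}

The next result is the main step of this section.

\begin{proposition}\label{prop-valuation}
Let $O$ be a $\sigma$-stable valuation ring of $K/\kk$ whose residue field $\kappa$ is finitely generated over $\kk$. Then $O$ is good.
\end{proposition}
\begin{proof}
Let $\mf{m}$ be the maximal ideal of $O$. As $O$ is $\sigma$-stable, $F := OR/\mf{m}R$ is a graded ring with $F_0 = \kappa$. Each $OR_n$ is $O$-free, so $\dim_\kappa F_n = d^2$ for $n \geq 1$. On either side $F$ is a cyclic $\kappa \otimes R$-module, and graded one-sided ideals are submodules. So $F$ is noetherian by Lemma~\ref{lem-Hilbert}.

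Let $N$ be the prime radical of $F$, and let $P_1, \ldots, P_s$ be the minimal primes. They are graded, and they differ from $F_{>0}$ because $F$ is noetherian and unbounded. By the graded Goldie theorem for prime rings \cite{GS}, the ideal $F_{>0} \cap \bigcap_{j \neq i} P_j$ contains a homogeneous element $c_i$ that is regular modulo $P_i$. Replace the $c_i$ by powers of a common degree $m$, and lift $\sum c_i$ to $b \in OR_m$.

Multiplication by $b$ on either side is injective on $F/N$. Since the Hilbert function of $F/N$ is bounded, it is bijective in large degree. Therefore $b$ acts surjectively in large degree on every finitely generated graded $F/N$-module. This applies to each $N^i/N^{i+1}$, and so $b$ acts surjectively on $F$ in large degree. Nakayama's lemma gives
\[ O R_n b = O R_{n+m} = b\, O R_n \quad \text{for } n \gg 0. \]
Thus $\Gamma := O R_{nm} b^{-n}$ is independent of $n \gg 0$, and $b\Gamma = \Gamma b$. It contains $R_{nm} b^{-n}$ for all $n\geq 0$ and is closed under multiplication.
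\end{proof}

\begin{proposition}\label{prop-good}
After blowing up finitely many fixed points and passing to a Veronese subring, we may assume the following.

$(1)$ Every fixed point is good in degree 1.

$(2)$ For each invariant curve $\xi$ there are $b_\xi \in \sO_\xi R_1$ and $\sO_\xi$-orders $\Gamma_\xi \subseteq \Lambda_\xi$, both normalized by $b_\xi$, such that $\Lambda_\xi$ is maximal and $\sO_\xi R_n = \Gamma_\xi b_\xi^n$ for all $n \geq 1$. We have $\Gamma_\xi = \Lambda_\xi$ for all but finitely many $\xi$.
\end{proposition}
\begin{proof}
Fix a maximal order $\Gamma$ on $X$, and let $U$ be the open set that is standard for $(\Gamma, z)$. By \eqref{eq-standard}, fixed points and invariant curves in $U$ are good in degree 1, and such curves satisfy (2) with $\Gamma_\xi=\Lambda_\xi$. Every invariant curve is good by Proposition~\ref{prop-valuation}. The fixed points outside $U$ make up finitely many curves and a finite set. On each of these curves, the data $(b, \Gamma)$ at the generic point spreads out to all but finitely many points. So only finitely many fixed points are not good, and the others are good in a common degree.

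Blow up the fixed points that are not good, and repeat. If this never stops, K\"onig's lemma gives an infinite sequence of such points $y_1, y_2,\ldots$, each on the exceptional curve of the one before. By \cite[Lemma~12]{Ab}, $O := \bigcup \sO_{y_i}$ is a valuation ring. It is $\sigma$-stable with residue field $\kk$, so it is good by Proposition~\ref{prop-valuation}. Choose an $O$-basis of the corresponding order. For $i \gg 0$, the ring $\sO_{y_i}$ contains the structure constants, the matrices of conjugation by $b^{\pm 1}$, the coordinates of 1 and of the generators of $R\ver{m}$, and the coefficients expressing $b$ as an element of $OR_m$. Then $y_i$ is good, a contradiction. So the process stops, and we obtain (1) by passing to a Veronese subring.

For each of the finitely many invariant curves outside $U$, apply Lemma~\ref{lem-exact}. The hereditary order obtained from $\Gamma_\xi$ by taking left orders of radicals is normalized by $b_\xi$. So a power of $b_\xi$ normalizes each of the finitely many maximal orders that contain it. A further Veronese subring satisfies (2).
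\end{proof}

\section{An ample model}\label{AMPLE}

We continue with the smooth model $X$ of Proposition~\ref{prop-good}, and construct the part of the data that is visible in codimension 1.

\begin{proposition}\label{prop-codim1}
There are a maximal order $\Lambda$ on $X$, a locally principal $\Lambda$-bimodule $\sB$ of degree 1, and a locally principal left ideal $\sC_0 \subseteq \Lambda$ with these properties.

$(1)$ At an invariant curve $\xi$, the stalk of $\Lambda$ is $\Lambda_\xi$, and $\sB_\xi=\Lambda_\xi b_\xi$. At a fixed point $x$, the element $b$ of Definition~\ref{def-good} generates $\sB_x$.

$(2)$ The set $\Omega := \Supp \Lambda/\sC_0$ contains no fixed point and no invariant curve.

$(3)$ We have $\sR_n \subseteq \sB^n$ for all $n$. For $n \gg 0$ we have $\sR_n \subseteq \sB^n \sC_0$, with equality at every curve that is not invariant.
\end{proposition}
\begin{proof}
Fix an order $\Gamma$ on $X$, and a dense open set $U$ that is standard for $(\Gamma,z)$ and on which $\Gamma$ is Azumaya. We first define the three sheaves at each curve. At invariant curves we use the formulas in (1), and we put $\sC_0 = \Lambda$.

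Let $\xi$ be a curve that is not invariant. Its orbit is infinite, so $\xi_i \in U$ for $|i| \gg 0$. Lemma~\ref{lem-stable} applies with $b_i = z$ and $\Gamma_i=\Gamma_{\xi_i}$. Hence
\[ P_i := R(i,j) z^{-j} \]
is independent of $j > i$, provided that $j \geq N'$. It is a right lattice over the maximal $\sO_\xi$-order $\Delta := z^j \Gamma_j z^{-j}$, which is also independent of $j \geq N'$. Write $P_i = p_i \Delta$, with $p_i \in Q_{-i}$, and define
\[ \Lambda_{\xi_i} := p_i \Delta p_i^{-1}, \qquad B(i,j) := p_i \Delta p_j^{-1}, \qquad \sB_{\xi_i} := B(i,i+1). \]
Then $B(i,j)B(j,l) = B(i,l)$. Since $R(i,j) P_j \subseteq P_i$, we have $R(i,j) \subseteq B(i,j)$.

For $i \geq N'$ we have $P_i = z^{-i}\Delta$. For $i \leq -N'$, Lemma~\ref{lem-stable}(2) gives $\Gamma_i P_i = P_i$ and $P_{i-1} = z P_i$. So $\Lambda_{\xi_i} = \Gamma_i$ for $|i| \geq N'$, and $R(i,j) = B(i,j)$ whenever $i<j$ and $|j| \geq N'$. If $i \leq -N'$ and $i<j$, then $R(i,j)$ is a left $\Lambda_{\xi_i}$-module. Thus
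\beq\label{eq-gap}
R(i,j) = B(i,j)\, \mf{c}_j
\eeq
for a left ideal $\mf{c}_j$ of $\Lambda_{\xi_j}$, which is independent of $i$ by Lemma~\ref{lem-stable}(2). We have $\mf{c}_j = \Lambda_{\xi_j}$ for $|j| \geq N'$, and \eqref{eq-gap} holds whenever $j - i \geq 2N'$. We put $(\sC_0)_{\xi_j} := \mf{c}_j$.

On an orbit of curves contained in $U$, these definitions give $\Gamma$, $\Gamma z$ and $\Gamma$. Only finitely many orbits of curves leave $U$. So our stalks differ from those of $\Gamma$, $\Gamma z$ and $\Gamma$ at only finitely many curves, and they define reflexive lattices $\Lambda$, $\sB$ and $\sC_0$. At points of infinite order, $\sB$ and $\sC_0$ are principal by Lemma~\ref{lem-principal}. For $\sB$, a generator on one side is a generator on the other, because $\Lambda$ is maximal.

Now let $x$ be a fixed point. By Lemma~\ref{lem-exact}, $\sO_x R_n = \Gamma' b^n = b^n \Gamma'$ for $n \gg 0$, for some $\sO_x$-order $\Gamma'$. Let $\xi$ be a curve through $x$. If $\xi$ is invariant, then $b b_\xi^{-1} \in \Lambda_\xi$ and $b_\xi b^{-1} \in \sO_\xi\Gamma'$. So $b b_\xi^{-1}$ has unit norm, and $b$ generates $\sB_\xi$. If $\xi$ is not invariant, then every $\xi_i$ passes through $x$, and $R(i,j) = b R(i+1,j)$ for $j-i \gg 0$. Hence $P_i = b P_{i+1}$, and again $b$ generates $\sB_\xi$. By reflexivity, $\sB_x = \Lambda_x b = b \Lambda_x$. This proves (1).

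It follows that $\Gamma' \subseteq \Lambda_x$, and that $b$ normalizes both orders. So the support of $\Lambda_x/\Gamma'$ in $\Spec \sO_x$ is $\sigma$-stable, and the curves in it are invariant. By \eqref{eq-gap}, $\sC_0 = \Lambda$ at every curve through $x$. This proves (2), and shows that $\sC_0$ is locally principal everywhere. Finally, $\sB^n$ and $\sB^n \sC_0$ are reflexive, so (3) may be checked at curves, where we have proved it.
\end{proof}

Passing to a Veronese subring, we assume that (3) holds for all $n \geq 1$. This replaces $\sB$ by a power and leaves $\Lambda$ and $\sC_0$ unchanged.

\begin{proposition}\label{prop-ample}
There is a birational morphism $\pi: X \to X'$ to a normal projective surface that contracts only invariant curves, with the following properties. The automorphism $\sigma$ descends to $X'$. The reflexive hulls of the direct images of $\Lambda$, $\sB$ and $\sC_0$ satisfy the conclusions of Propositions~\ref{prop-good} and \ref{prop-codim1} on $X'$. On $X'$, the sheaf $\Nrd \sB$ is ample.
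\end{proposition}
\begin{proof}
Let $L := \Nrd \sB$ and $M_n := \Nrd(\sB^n \sC_0)$. Then $M_n \equiv nL - \Omega'$ for an effective divisor $\Omega'$ with support $\Omega$. The norms of elements of $R_n$ are sections of $M_n$. At every curve, $\sR_n$ contains a generator of $\sB^n \sC_0$. So by Lemma~\ref{lem-general}, $M_n$ has finite base locus. Thus $M_n$ is nef, and it is semiample by Zariski's theorem \cite[Theorem~6.2]{Za}. Letting $n \to \infty$, we see that $L$ is nef. The sections $\Nrd(v b_0) = v^d \Nrd(b_0)$, for $v \in V_0$, define a generically finite map. So $M_1$ and $L$ are big.

There are therefore only finitely many curves $C$ with $L . C = 0$. They are permuted by $\sigma$, so they are invariant, and none is a component of $\Omega$. For such a curve, $0 \leq M_1 . C = - \Omega' . C \leq 0$. So $C$ is disjoint from $\Omega$, and $M_2 . C = 0$. Conversely, $M_2 . C = 0$ implies $L.C = 0$, since $M_2 \equiv M_1 + L$. Let $\pi: X \to X'$ be the morphism to a normal surface defined by large multiples of $M_2$. It contracts exactly these curves, so $\sigma$ descends to $X'$.

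By Lemma~\ref{lem-general}, a general $b \in R_1$ generates $\sB$ at the generic point of each contracted curve. The section $\Nrd b$ of $L$ then vanishes nowhere on those curves, because $L$ has degree 0 on them. So $b$ generates $\sB$ near the exceptional locus. Let $x$ be the image of a contracted curve. It is a fixed point, and the reflexive hulls on $X'$ satisfy
\[ \sB_x = \Lambda_x b = b \Lambda_x, \qquad (\sC_0)_x = \Lambda_x, \qquad R_n \subseteq \Lambda_x b^n. \]
Thus $x$ is good in degree 1. Nothing has changed at the other points or at the curves of $X'$. The new sheaf $\Nrd \sB$ pulls back to $L$, so it is ample by the Nakai-Moishezon criterion.
\end{proof}

The conclusions of Lemma~\ref{lem-model}(1) and (2) also pass to $X'$. The components of $\Omega$ have infinite orbits, so after a further Veronese we are in the following situation.

\begin{assnot}\label{assnot2}
The surface $X$ is normal, and Lemma~\ref{lem-model}$(1),(2)$ and the conclusions of Propositions~\ref{prop-good} and \ref{prop-codim1} hold on $X$, the latter for all $n \geq 1$. The sheaf $\Nrd \sB$ is ample, and $\Omega \cap \sigma \Omega$ is finite.

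For $n\geq 1$ we put $\sH_n := \sB^n \sC_0$. Along the orbit of a point $x$, we write $B(i,j)$ and $H(i,j)$ for the stalks of $\sB^{j-i}$ and $\sH_{j-i}$ at $x_i$. We let $Y_0$ be the union of the finitely many invariant curves with $\Gamma_\xi \neq \Lambda_\xi$.
\end{assnot}

\section{The 0-dimensional data and transversality}\label{DIM0}

Assume Assumption-Notation~\ref{assnot2}. Let $W_n$ be the finite set of points of $X \smallsetminus Y_0$ where $\sR_n \neq \sH_n$, and put
\[ V := W_1 \cup W_2 \cup \bigl( (\sigma^{-1} \Omega \cap \sigma^{-2} \Omega) \smallsetminus Y_0 \bigr). \]
The first lemma is the analog of \cite[Lemma~4.1]{Si}, and has the same proof.

\begin{lemma}\label{lem-orbits}
If $x \notin Y_0$ and $x_i, \ldots, x_{j-1} \notin V$, then $R(i,j) = H(i,j)$.
\end{lemma}
\begin{proof}
At a point $y$ with $\sigma^n y \notin \Omega$ we have $\sH_n \sH_m = \sH_{n+m}$. So
\[ W_{n+m} \subseteq W_n \cup \sigma^{-n} W_m \cup \sigma^{-n} \Omega. \]
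Using this for $n=1$ and $n=2$, we find by induction that $W_l \subseteq V \cup \cdots \cup \sigma^{-(l-1)} V$.
\end{proof}

\begin{proposition}\label{prop-omega}
For every point $x$, there are only finitely many $j$ with $x_j \in \Omega$.
\end{proposition}
\begin{proof}
This is clear if the orbit is not dense, since $\Omega$ contains no fixed point and no invariant curve. Suppose that it is dense. By Lemma~\ref{lem-orbits} there is $N$ such that $R(i,j) = H(i,j)$ whenever $N \leq i<j$ or $i<j \leq -N$. Write $(\sC_0)_{x_j} = \Lambda_{x_j} c_j$, and let $\mf{m}_j$ be the maximal ideal of $\sO_{x_j}$. If $x_j \in \Omega$, then $c_j$ is not a unit, so it is a zero divisor on both sides in the finite-dimensional algebra $\Lambda_{x_j}/\mf{m}_j \Lambda_{x_j}$.

Fix $i \geq N$, and for $j>i$ put
\[ J_j := H(i,j) \cap \mf{m}_i B(i,j). \]
This contains $\mf{m}_i H(i,j)$, and does so strictly if $x_j \in \Omega$. For $i<j'<j$ we have
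\[ J_{j'} R(j',j) \subseteq \mf{m}_i B(i,j') H(j',j) = \mf{m}_i H(i,j). \]
So $\bigoplus J_j$ is a subbimodule of $\sO_{x_i} R$ that needs a new generator for each $j>i$ with $x_j \in \Omega$. By Lemma~\ref{lem-Hilbert} there are finitely many such $j$.

Now fix $j \leq -N$, and for $i<j$ put
\[ J'_i := H(i,j) \cap c_i^{-1} H(i,j) \mf{m}_j. \]
Since $H(i,j)$ is a principal left $\Lambda_{x_i}$-module, $J'_i$ contains $H(i,j) \mf{m}_j$, and does so strictly if $x_i \in \Omega$. For $i<i'<j$ we have
\[ R(i,i') J'_{i'} \subseteq B(i,i') c_{i'} \cdot c_{i'}^{-1} H(i',j) \mf{m}_j = H(i,j) \mf{m}_j. \]
Applying Lemma~\ref{lem-Hilbert} to $R \sO_{x_j}$, we see that there are finitely many $i<j$ with $x_i \in \Omega$.
\end{proof}

Let $Y$ be the union of $Y_0$ and the closures of those orbits of points of $V$ that are not dense. This is a proper closed $\sigma$-stable set. For $n \geq 1$, define a lattice $\sT_n$, with $\sR_n \subseteq \sT_n \subseteq \sH_n$, by
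\[ (\sT_n)_x := (\sH_n)_x \ \text{ for } x \in Y, \qquad (\sT_n)_x := (\sR_n)_x \ \text{ for } x \notin Y. \]
It has finite colength in $\sH_n$. Checking on stalks, we see that $\sT_n \sT_m \subseteq \sT_{n+m}$.

\begin{lemma}\label{lem-conductor}
There is $e$ such that $\sI_Y^e \sT_n \subseteq \sR_n$ for all $n \geq 1$.
\end{lemma}
\begin{proof}
We must kill $H(i,j)/R(i,j)$ by a fixed power of $\sI_Y$, for all $x \in Y$ and $i<j$. Each of these modules is supported on $Y$, so is killed by some power.

Let $\Gamma$ be an order on $X$ with stalk $\Gamma_\xi$ at each curve $\xi \subseteq Y$, and let $b \in R_1$ be general. By Lemma~\ref{lem-general}, these curves are standard for $(\Gamma,b)$. So there is $e_0$ such that all but finitely many points $x \in Y$ are standard and satisfy
\[ \sB_x = \Lambda_x b, \qquad x \notin \Omega, \qquad \sI_Y^{e_0} \Lambda_x \subseteq \Gamma_x \subseteq \Lambda_x. \]
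By \eqref{eq-standard}, the exponent $e_0$ works whenever $x_i, \ldots, x_j$ all have these properties. This leaves finitely many orbits.

If $x$ is fixed, then $\sO_x R_n = \Gamma' b_x^n$ and $(\sH_n)_x = \Lambda_x b_x^n$ for $n \gg 0$, with $\Gamma'$ and $b_x$ as in Lemma~\ref{lem-exact}. So one exponent works for all $n$. If $x$ has infinite orbit, then Lemma~\ref{lem-stable} applies with $b_i=b$, and its formulas also hold for the modules $H(i,j)$. The exponent $e_0$ works if $i \geq N'$ or $j \leq -N'$. In all other cases, multiplication by powers of $b$ reduces us to the finitely many pairs with $-N' \leq i<j \leq N'$.
\end{proof}

It remains to describe $\sT_n$ along the finitely many dense orbits that meet $V$. Fix such an orbit. By Lemma~\ref{lem-orbits} and Proposition~\ref{prop-omega}, there is $N$ such that $x_i\notin \Omega$ for $|i|\geq N$, and $R(i,j) = B(i,j)$ whenever $N \leq i<j$ or $i<j \leq -N$. So Lemma~\ref{lem-stable} applies, with $\Gamma_i = \Lambda_{x_i}$ and with $b_i$ a generator of $B(i,i+1)$. We enlarge $N$ and $N'$ so that they serve for all of these orbits.

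\begin{proposition}\label{prop-CD}
If $R(i,j) \neq H(i,j)$ for some $j - i \geq 2N'$, then the orbit is critically dense.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem-model}(2), there is a proper closed set $Z$ that contains $x_l$ for infinitely many positive $l$ and for infinitely many negative $l$. By Lemma~\ref{lem-stable}, the lengths of the modules $H(i,j)/R(i,j)$ are bounded, say by $e$.

Either $i \leq -N'$ or $j \geq N'$. Suppose that $i \leq -N'$. Then $R(l,j) \neq H(l,j)$ for all $l \leq i$. Choose an affine open set $U$ containing infinitely many $x_l \in Z$ with $l \leq i$, and choose $0 \neq f \in \sO(U)$ vanishing on $Z \cap U$. By Lemma~\ref{lem-Hilbert}, the $(\sO(U),R)$-bimodule
\[ M := \bigoplus_{n \geq 1} \sH_n(U) \cap f^{-e} \sR_n(U) \]
is generated in degrees at most some $n_0$. At a point $x_l \in Z \cap U$, the localization of $M_n$ is $H(l,l+n)$. For $l \ll 0$ and $n \leq n_0$, this is $R(l,l+n)$. Hence $H(l,j) \subseteq R(l,j)$ for such $l$, a contradiction.

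If $j \geq N'$, then $R(i,l) \neq H(i,l)$ for all $l \geq j$. The same argument applies, using the right $\sO_X$-structure, the left action of $R$, and points $x_l \in Z$ with $l \gg 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-main}(2)]
Choose $m \geq 2N'$ divisible by $d$, and replace $R$, $\sigma$, $\sB$ and $\sT_n$ by $R\ver{m}$, $\sigma^m$, $\sB^m$ and $\sT_{mn}$. We keep the old indexing along orbits. Each of the orbits just considered splits into $m$ new orbits, and each new orbit contains a unique point $x_s$ with $-N' < s \leq m - N'$. Its other points $x_i$ have $|i| \geq N'$, and so are not in $\Omega$. By Lemma~\ref{lem-stable}, there are a right ideal $\mf{a}$, a two-sided ideal $\mf{d}$ and a left ideal $\mf{c}$ of $\Lambda_{x_s}$ such that, for $i<j$ congruent to $s$ modulo $m$,
\[ R(i,j) = \begin{cases}
\mf{a}\, B(s,j) & \text{if } i = s, \\
B(i,s)\, \mf{d}\, B(s,j) & \text{if } i<s<j, \\
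B(i,s)\, \mf{c} & \text{if } j = s, \\
B(i,j) & \text{otherwise.}
\end{cases} \]
The inclusion $R(i,s) R(s,j) \subseteq R(i,j)$ gives $\mf{c}\mf{a} \subseteq \mf{d}$. The ideals $\mf{a}$ and $\mf{d}$ have finite colength in $\Lambda_{x_s}$, and $\mf{c}$ has finite colength in $(\sC_0)_{x_s}$.

Let $\sA$, $\sD$ and $\sC$ have these stalks at the finitely many points $x_s$, and let them agree with $\Lambda$, $\Lambda$ and $\sC_0$ elsewhere. This defines order data $\DD$. We have
\[ \sT_n = \sA \sB (\sD\sB)^{n-1} \sC. \]
Indeed, this is the formula above on the orbits we have considered, and on all other orbits both sides equal $\sH_n$. Since $d$ divides $m$, the new sheaf $\Nrd \sB$ is numerically the $d$'th power of an ample sheaf. So $\DD$ is transverse, by Propositions~\ref{prop-omega} and \ref{prop-CD}.

By construction, $R \subseteq T(\DD)$ and $\sR_n = \sT_n$ on $X \smallsetminus Y$. As $Y$ is $\sigma$-stable, Lemma~\ref{lem-conductor} gives $\sI_Y^e \sT_n = \sT_n \sI_Y^e \subseteq \sR_n$. By Proposition~\ref{prop-finite}, $T(\DD)$ is a finitely generated left and right $R$-module.
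\end{proof}

\section{The rings $T(\DD)$}\label{NOETH}

In this section $\DD$ is arbitrary transverse order data. We prove Theorem~\ref{ithm-main}(1) by checking the hypotheses of Theorem~\ref{thm-VdB}. For $d=1$ this is done in \cite{Si-prop}.

It is enough to work on the right. To see this, let $\Lambda' := \sC_0^{-1} \sC_0$ be the right order of $\sC_0$, and put $\sB' := \sC_0^{-1} \sB \sC_0$ and $\sD' := \sC_0^{-1} \sD \sC_0$. Then
\[ \sT_n = (\sA \sC_0)\, \sB' (\sD' \sB')^{n-1} (\sC_0^{-1} \sC). \]
Here $\sA\sC_0$ is a right ideal of $\Lambda'$, whose reflexive hull $\sC_0$ is locally principal with $\Supp \Lambda'/\sC_0=\Omega$. The left ideal $\sC_0^{-1}\sC$ has finite colength in $\Lambda'$, and $\Nrd \sB' \equiv \Nrd \sB$. So the opposite ring of $T(\DD)$ is also defined by transverse order data, with $\sigma^{-1}$ in place of $\sigma$.

\begin{proposition}\label{prop-noeth}
The bimodule algebra $\sT$ is right noetherian.
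\end{proposition}
\begin{proof}
Let $\sJ = \bigoplus_{n \geq 1} \sJ_n$ be a nonzero graded right ideal. Put
\[ \sF := \sum_{s \geq 1} \sJ_s \sA \sB^{-s} \subseteq \Lambda. \]
This is a nonzero right ideal, so $Z := \Supp \Lambda/\sF$ is a proper closed set. Choose $n_0$ such that $\sF$ is the sum of the terms with $s \leq n_0$. For $n>n_0$ put $\sN_n := \sum_{s \leq n_0} \sJ_s \sT_{n-s} \subseteq \sJ_n$. We compare $\sN_n$ with $\sJ_n$ at a point $x$.

Suppose first that $\sigma^t x \notin \Sigma$ for all $t \geq 0$. At $x$ we then have
\[ \sN_n = \sF \sB^n \sC_0 \subseteq \sJ_n \subseteq \sF \sB^n \cap \sB^n \sC_0. \]
Write $(\sB^n)_x = \Lambda_x q$ and $(\sB^n \sC_0)_x = \Lambda_x c q$. Then $\Nrd c$ cuts out $\sigma^{-n} \Omega$ near $x$. By transversality, for $n \gg 0$ the set $\sigma^{-n}\Omega$ contains no associated point of $\Lambda/\sF$. Then $\Nrd c = c c^\sharp$ acts injectively on $\Lambda_x/\sF_x$, and so does right multiplication by $c$. Thus $\sF_x \cap \Lambda_x c = \sF_x c$. So $\sN_n = \sJ_n$ at $x$, for all $n$ beyond a bound that does not depend on $x$.

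Suppose next that $\sigma^t x \in \Sigma$ for some $t > n_0$, and that $x \notin Z$. At $x$ we have $\sT_n = \sB^s \sT_{n-s}$ for $s \leq n_0$. Hence $\sN_n = \sF \sT_n = \sT_n$ at $x$, and again $\sN_n = \sJ_n$.

By critical density, only finitely many points $x$ remain. For each of them, $\sT_1 = \sB$ at $\sigma^n x$ for $n \gg 0$. So the stalks $(\sJ_n \sB^{-n})_x$ eventually form an ascending chain in $\Lambda_x$. This chain stabilizes, and then $\sJ_{n+1} = \sJ_n \sT_1$ at $x$. It follows that $\sJ$ is generated in bounded degree.
\end{proof}

For ampleness we need a Riemann-Roch formula. We write $\chi$ for the Euler characteristic on $X$.

\begin{lemma}\label{lem-RR}
Let $\sP$ be a locally principal right $\Lambda$-lattice and $\sQ$ a locally principal left $\Lambda$-lattice, of any degrees. Then
\[ \chi(\sP\sQ) - \chi(\sP) - \chi(\sQ) + \chi(\Lambda) = \Nrd \sP \,.\, \Nrd \sQ. \]
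\end{lemma}
\begin{proof}
Multiplying $\sP$ on the left and $\sQ$ on the right by powers of $z$, we may assume that both have degree 0. Let $X^\circ$ be the open set where $X$ is smooth and $\Lambda$ is Azumaya. Consider injections $\sP' \to \sP$ and $\sQ' \to \sQ$ of locally principal right and left modules. Suppose that the supports of the two cokernels meet in a finite subset of $X^\circ$. We claim that
\beq\label{eq-RR}
\chi\bigl( (\sP/\sP') \otimes^{\mathbf L}_\Lambda (\sQ/\sQ') \bigr) = (\Nrd \sP - \Nrd \sP') . (\Nrd \sQ - \Nrd \sQ').
\eeq
After completing at a point of intersection, $\Lambda$ is a matrix algebra over $\widehat{\sO}_x$, and the injections are given by matrices $p$ and $q$. By Morita equivalence, the local contribution to the left side is the Euler characteristic of $\operatorname{coker} p \otimes^{\mathbf L} \operatorname{coker} q^t$ over $\widehat{\sO}_x$. This is the intersection multiplicity of $\det p$ and $\det q$, which proves \eqref{eq-RR}.

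Now take $\sP' = \sQ' = \Lambda(-a)$ with $a \gg 0$. Map $\sP'$ to $\sP$ and to $\Lambda$ by general sections. By Lemma~\ref{lem-general}, the cokernels are supported on curves that meet $X \smallsetminus X^\circ$ in a finite set. Then map $\sQ'$ to $\sQ$ and to $\Lambda$ by general sections. These are generators on that finite set and at the generic points of those curves. So \eqref{eq-RR} holds for the four pairs $(\sP, \sQ)$, $(\Lambda, \sQ)$, $(\sP, \Lambda)$ and $(\Lambda, \Lambda)$. Expand each left side as a sum of four Euler characteristics, and take the alternating sum of the four identities. All terms involving $\sP'$ or $\sQ'$ cancel, and the lemma follows.
\end{proof}

Let $\sL \subset K$ be ample with $\Nrd \sB \equiv \sL^{\otimes d}$. Put $\sE := \sL^{-1} \sB$, and for $n \in \ZZ$ put $\sQ_n := \sE^n \sL^{-1} \sC_0$. Then $\Nrd \sE \equiv 0$, and
\beq\label{eq-Qn}
\sB^n \sC_0 = \sL_{n+1} \sQ_n \quad \text{for } n \geq 0.
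\eeq

\begin{lemma}\label{lem-bounded}
The sheaves $\sQ_n$ form a bounded family.
\end{lemma}
\begin{proof}
The numerical class of $\Nrd \sQ_n$ is constant. By Lemma~\ref{lem-RR} with $\sP = \Lambda(a)$, the Hilbert polynomials of the $\sQ_n$ differ only in their constant terms. By the same lemma with $\sP = \sE$,
\[ \chi(\sQ_n) = \chi(\sQ_0) + n \bigl( \chi(\sE) - \chi(\Lambda) \bigr) \quad \text{for all } n \in \ZZ. \]

We bound slopes of subsheaves as in \cite{HS}. Choose $a$ such that $\Lambda(a)$ is globally generated, and let $\sF$ be the maximal destabilizing subsheaf of $\sQ_n$. Since $D$ is a division ring, $\Lambda\sF$ has full rank in $\sQ_n$. It is a quotient of a sum of copies of $\sF(-a)$. So the slope of $\sF(-a)$ is at most that of $\sQ_n$, which is independent of $n$.

By Theorem~\ref{thm-Langer}, the $\sQ_n$ with $\chi(\sQ_n) \geq \chi(\sQ_0)$ form a bounded family, and so have only finitely many Euler characteristics. As $n$ ranges over all of $\ZZ$, this forces $\chi(\sE) = \chi(\Lambda)$. So this family contains every $\sQ_n$.
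\end{proof}

\begin{proposition}\label{prop-Tample}
The sequence $\{\sT_n\}$ is right ample.
\end{proposition}
\begin{proof}
Let $\sI\subseteq \sO_X$ be an ideal sheaf cosupported on $\Sigma$ that kills $\Lambda/\sA$, $\Lambda/\sD$ and $\sC_0/\sC$. Put $\sG_n := \sI \sI^\sigma \cdots \sI^{\sigma^n} \sL_{n+1}$. By \eqref{eq-Qn} there is a map $\sG_n \otimes \sQ_n \to \sT_n$ that is an isomorphism off a finite set.

By Lemma~\ref{lem-bounded} there are integers $a_0, a_1$, independent of $n$, and presentations
\[ \sO_X(-a_1)^{\oplus} \to \sO_X(-a_0)^{\oplus} \to \sQ_n \to 0. \]
Let $\sF$ be coherent. By Theorem~\ref{thm-commample}, for $n \gg 0$ the sheaves $\sF(-a_i) \otimes \sG_n$ have no higher cohomology. Tensor the presentation with $\sF \otimes \sG_n$. Since $H^2$ is right exact on a surface, $\sF \otimes \sG_n \otimes \sQ_n$ has no higher cohomology. The map from this sheaf to $\sF \otimes \sT_n$ has kernel and cokernel of finite support, so $\sF \otimes \sT_n$ has no higher cohomology either. Applying this to $\sF(-1)$ and $\sF(-2)$, we see that $\sF \otimes \sT_n$ is 0-regular, hence globally generated, for $n \gg 0$.
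\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-main}(1)]
The ring $T = T(\DD)$ is a connected graded subring of $Q$. It is noetherian by Theorem~\ref{thm-VdB}, Propositions~\ref{prop-noeth} and \ref{prop-Tample}, and the symmetry noted at the start of the section. For $n \gg 0$, the sheaf $\sT_n(-1)$ is globally generated. So $T_n$ contains the product of $H^0(X, \sO_X(1))$ with a subspace that spans $Q_n$, and it follows that $Q_{\gr}(T) = Q$.

Finally, $\dim T_n = \chi(\sT_n)$ for $n \gg 0$, and the colength of $\sT_n$ in $\sB^n \sC_0$ is $O(n)$. By \eqref{eq-Qn}, Lemma~\ref{lem-RR} and Lemma~\ref{lem-bounded}, $\chi(\sB^n\sC_0) = \frac12 d^2 (\sL.\sL) n^2 + O(n)$. So $T$ has GK-dimension 3.
\end{proof}

\section{The classification and its consequences}\label{FINAL}

We complete the classification by describing the subrings over which $T(\DD)$ is finite.

\begin{lemma}\label{lem-ideals}
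Let $\DD$ be transverse. Every nonzero graded ideal $J$ of $T = T(\DD)$ contains an ideal $\mf{c}(Y,n_0)$.
\end{lemma}
\begin{proof}
Put $\sJ := J \sT$. By Theorem~\ref{thm-VdB}, $J_n = H^0(X, \sJ_n)$ for $n \gg 0$. The sheaves $\sT_n/\sJ_n$ are torsion for $n \gg 0$. Let $Z_N$ be the union of their supports for $n \geq N$. Since the right $\sT$-module $(\sT/\sJ)_{\geq N}$ is generated in bounded degree, $Z_N$ is closed, and this module is killed by a power of the ideal sheaf of $Z_N$. The descending chain $Z_N$ stabilizes to a proper closed set $Z$.

Choose $s_0\geq 1$ such that $\sT_s$ is globally generated for $s \geq s_0$. Then $\sT_s \sJ \subseteq \sJ$ for such $s$. By Proposition~\ref{prop-noeth} there is $s_1$ with $\sT_n = \sum_{s=s_0}^{s_1} \sT_s \sT_{n-s}$ for $n \gg 0$. Hence $Z \subseteq \bigcup_{s=s_0}^{s_1} \sigma^{-s} Z$. It follows that $Z' := \bigcup_{s=0}^{s_1} \sigma^{-s} Z$ satisfies $\sigma Z' \subseteq Z'$, so $Z'$ is $\sigma$-stable. Let $Y$ be defined by a large power of the ideal sheaf of $Z'$. Then $\sI_Y \sT_n \subseteq \sJ_n$ for $n \gg 0$, as required.
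\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-class}]
Let $R$ be a birationally PI projective surface. By Theorem~\ref{ithm-main}, after passing to a Veronese subring we have $R \subseteq T = T(\DD)$, where $T$ is finite over $R$ on both sides and has the same graded quotient ring. Clearing denominators, we find nonzero homogeneous $a, a' \in R$ with $aT \subseteq R$ and $Ta' \subseteq R$. Then $Ta'aT$ is a nonzero ideal of $T$ contained in $R$. By Lemma~\ref{lem-ideals}, $R$ contains an ideal $\mf{c} = \mf{c}(Y,n_0)$. So $R$ is obtained from $T$ by gluing, with $S = R/\mf{c}$.

Conversely, let $R \subseteq T$ be the preimage of $S \subseteq T/\mf{c}$. Then $T$ is finite over $R$ on both sides. Let $I$ be a right ideal of $R$. The right ideal $I\mf{c}$ of $T$ is finitely generated over $T$, and hence over $R$. Also $I/I\mf{c}$ is an $S$-submodule of $IT/I\mf{c}$, which is finitely generated over $T/\mf{c}$ and therefore noetherian over $S$. So $I$ is finitely generated. By symmetry, $R$ is noetherian. It has the same GK-dimension as $T$, and it has the same graded quotient ring because it contains $\mf{c} \neq 0$.
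\end{proof}

Recall that two graded orders $R, R'$ in $Q$ are {\em equivalent} if $aRa' \subseteq R'$ and $bR'b' \subseteq R$ for some nonzero homogeneous $a,a',b,b' \in Q$. Up to this relation, both the gluing and the ideals $\sA$ and $\sC$ disappear.

\begin{corollary}\label{cor-equiv}
Let $R$ be a birationally PI projective surface. Then some Veronese subring of $R$ is equivalent to a noetherian na\"ive blowup
\[ T' = \bigoplus_{n \geq 0} H^0\bigl(X, (\sD \sB)^n\bigr). \]
Here $\sB$ is a locally principal bimodule with ample norm over a maximal order $\Lambda$, and $\sD$ is a two-sided ideal of $\Lambda$ cosupported on finitely many points with critically dense orbits.
\end{corollary}
\begin{proof}
By the proof of Theorem~\ref{ithm-class}, a Veronese subring of $R$ is equivalent to $T = T(\DD)$. The ring $T'$ is defined by the transverse data in which $(\sA, \sD, \sC)$ is replaced by $(\sD, \sD, \Lambda)$. Put $\sN_n := (\sD\sB)^n$. Then
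\[ \sT_s \sN_n (\sN_s \sC) \subseteq \sT_{n+2s}, \qquad (\sN_s \sD) \sT_n \sN_s \subseteq \sN_{n+2s}. \]
For $s \gg 0$, each of $\sT_s$, $\sN_s \sC$, $\sN_s \sD$ and $\sN_s$ has a nonzero section, by Proposition~\ref{prop-Tample} applied to the corresponding data. So $T$ and $T'$ are equivalent.
\end{proof}

A ring is {\em strongly noetherian} if it remains noetherian after tensoring over $\kk$ with any commutative noetherian $\kk$-algebra. For birationally commutative algebras generated in degree 1, this condition leads to twisted homogeneous coordinate rings \cite{RZ}. Our last result is an analog for birationally PI surfaces, with generators in any degrees.

\begin{corollary}\label{cor-strong}
If $R$ is strongly noetherian, then $\Sigma = \emptyset$ in Theorem~\ref{ithm-main}$(2)$. Thus $T(\DD) = \kk \oplus \bigoplus_{n \geq 1} H^0(X, \sB^n \sC)$, where $\sC$ is a locally principal left ideal of $\Lambda$.
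\end{corollary}
\begin{proof}
The Veronese subring $R\ver{m}$ is strongly noetherian. By generic flatness \cite[Theorem~0.1]{ASZ}, there is a nonempty open set on which the sheaves $\sO_X R_{mn}$ are all locally free, for both the left and the right $\sO_X$-structure. By the last assertion of Theorem~\ref{ithm-main}(2), the same is true of the $\sT_n$.

Suppose that $p \in \Sigma$. If $\sD \neq \Lambda$ or $\sC \neq \sC_0$ at $p$, then for each $t \geq 1$ some $\sT_n$ is not reflexive at $\sigma^{-t} p$. If $\sA \neq \Lambda$ at $p$, then for each $n\geq 1$ the sheaf $\sT_n$, with its right structure, is not reflexive at $\sigma^n p$. In either case these points are dense in $X$, a contradiction.
\end{proof}

We end by noting that transversality is easier to check in characteristic 0. By the dynamical Mordell-Lang theorem for automorphisms \cite{BGT}, if an orbit meets a closed set infinitely often, then it does so along an infinite arithmetic progression. So dense orbits are critically dense, and the condition on $\Omega$ says only that $\Omega$ contains no periodic point and no periodic curve.

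\begin{thebibliography}{KRS}

\bibitem[Ab]{Ab}
S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem[Ar]{Ar}
M.~Artin, \emph{Some problems on three-dimensional graded domains}, Representation theory and algebraic geometry (Waltham, MA, 1995), London Math. Soc. Lecture Note Ser., vol. 238, Cambridge Univ. Press, 1997, pp.~1--19.

\bibitem[ASZ]{ASZ}
M.~Artin, L.~W. Small, and J.~J. Zhang, \emph{Generic flatness for strongly Noetherian algebras}, J. Algebra \textbf{221} (1999), 579--610.

\bibitem[AS1]{AS}
M.~Artin and J.~T. Stafford, \emph{Noncommutative graded domains with quadratic growth}, Invent. Math. \textbf{122} (1995), 231--276.

\bibitem[AS2]{AS2}
M.~Artin and J.~T. Stafford, \emph{Semiprime graded algebras of dimension two}, J. Algebra \textbf{227} (2000), 68--123.

\bibitem[AV]{AV}
M.~Artin and M.~Van~den Bergh, \emph{Twisted homogeneous coordinate rings}, J. Algebra \textbf{133} (1990), 249--271.

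\bibitem[AZ]{AZ}
M.~Artin and J.~J. Zhang, \emph{Abstract Hilbert schemes}, Algebr. Represent. Theory \textbf{4} (2001), 305--394.

\bibitem[BGT]{BGT}
J.~P. Bell, D.~Ghioca, and T.~J. Tucker, \emph{The dynamical Mordell-Lang problem for \'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.

\bibitem[Ch]{Ch}
D.~Chan, \emph{Twisted rings and moduli stacks of ``fat'' point modules in non-commutative projective geometry}, Adv. Math. \textbf{229} (2012), 2184--2209.

\bibitem[GS]{GS}
K.~R. Goodearl and J.~T. Stafford, \emph{The graded version of Goldie's theorem}, Contemp. Math., vol. 259, Amer. Math. Soc., 2000, pp.~237--240.

\bibitem[HS]{HS}
N.~Hoffmann and U.~Stuhler, \emph{Moduli schemes of generically simple Azumaya modules}, Doc. Math. \textbf{10} (2005), 369--389.

\bibitem[KRS]{KRS}
D.~S. Keeler, D.~Rogalski, and J.~T. Stafford, \emph{Na\"ive noncommutative blowing up}, Duke Math. J. \textbf{126} (2005), 491--546.

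\bibitem[La]{La}
A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. (2) \textbf{159} (2004), 251--276.

\bibitem[MR]{MR}
J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, Graduate Studies in Mathematics, vol.~30, Amer. Math. Soc., 2001.

\bibitem[Re]{Re}
I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[Ro1]{R-generic}
D.~Rogalski, \emph{Generic noncommutative surfaces}, Adv. Math. \textbf{184} (2004), 289--341.

\bibitem[Ro2]{R-GK}
D.~Rogalski, \emph{GK-dimension of birationally commutative surfaces}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5921--5945.

\bibitem[RS1]{RS-0}
D.~Rogalski and J.~T. Stafford, \emph{Na\"ive noncommutative blowups at zero-dimensional schemes}, J. Algebra \textbf{318} (2007), 794--833.

\bibitem[RS2]{RS}
D.~Rogalski and J.~T. Stafford, \emph{A class of noncommutative projective surfaces}, Proc. Lond. Math. Soc. (3) \textbf{99} (2009), 100--144.

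\bibitem[RZ]{RZ}
D.~Rogalski and J.~J. Zhang, \emph{Canonical maps to twisted rings}, Math. Z. \textbf{259} (2008), 433--455.

\bibitem[Si1]{Si}
S.~J. Sierra, \emph{Classifying birationally commutative projective surfaces}, arXiv:0910.5018.

\bibitem[Si2]{Si-prop}
S.~J. Sierra, \emph{Geometric algebras on projective surfaces}, J. Algebra \textbf{324} (2010), 1687--1730.

\bibitem[VdB]{VdB}
M.~Van~den Bergh, \emph{A translation principle for the four-dimensional Sklyanin algebras}, J. Algebra \textbf{184} (1996), 435--490.

\bibitem[Za]{Za}
O.~Zariski, \emph{The theorem of Riemann-Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. (2) \textbf{76} (1962), 560--615.

\end{thebibliography}

\end{document}
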